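\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage[top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
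\newcommand{\cP}{\mathcal P}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The higher Liv\v{s}ic theorem on nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Katok--Katok conjecture on higher cohomology for actions of $\ZZ^k$ by ergodic automorphisms of an arbitrary compact nilmanifold. The main point is the top degree, where we show that a smooth cocycle is a smooth coboundary exactly when it vanishes on all periodic orbits. A descent argument reduces this to the vanishing of one distribution, and an induction reduces that to Heisenberg nilmanifolds. There we prove a non-vanishing theorem for sums of theta functions over orbits of groups of units. Neither hyperbolicity nor semisimplicity is assumed.
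\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Liv\v{s}ic showed in \cite{Liv} that periodic orbits carry all the obstructions to solving the cohomological equation over a transitive Anosov diffeomorphism, and de la Llave, Marco and Moriy\'on \cite{LMM} showed that smooth data give smooth solutions. The proof depends on the closing lemma. For partially hyperbolic maps one normally has to use other obstructions (see \cite{Wil}), although Veech \cite{Vee} proved that periodic orbits still suffice for ergodic automorphisms of tori.

For actions of $\ZZ^k$ and $\RR^k$ with $k\ge2$ the first cohomology behaves differently: Katok and Spatzier \cite{KS} found that for the standard Anosov actions it consists of constants. A.~Katok and S.~Katok \cite{KK1,KK2} then showed, for actions by toral automorphisms, that the obstructions of Liv\v{s}ic reappear in degree $k$. In degrees $1,\dots,k-1$ every smooth cocycle is cohomologous to a constant, while in degree $k$ the class of a cocycle is determined by its sums over periodic orbits. They conjectured that the same is true of all the standard Anosov actions. For $\ZZ^k$ these are the actions by automorphisms of nilmanifolds and infranilmanifolds. On nilmanifolds, Gorodnik and Spatzier \cite{GS} proved exponential mixing and deduced the rigidity of cocycles of degree one. For certain homogeneous actions of $\RR^k$, Ram\'{\i}rez \cite{Ram} described the higher cohomology in terms of invariant distributions.

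In this paper we settle the case of nilmanifolds. Let $\alpha$ be an action of $\ZZ^k$ by automorphisms of a compact nilmanifold $M$, with $\alpha(a)$ ergodic for every $a\neq0$, and let $a_1,\dots,a_k$ be the standard basis of $\ZZ^k$. We show in Theorem~\ref{th:main} that a function $f\in C^\infty(M)$ has the form
\[
f=\sum_{i=1}^k\bigl(h_i\circ\alpha(a_i)-h_i\bigr),\qquad h_i\in C^\infty(M),
\]
if and only if its sum over every finite orbit is zero. For $k=1$ this extends Veech's theorem to all ergodic automorphisms of nilmanifolds. The statement about the intermediate degrees comes out of the first step of the proof. We do not treat Weyl chamber flows, which are the other main class of standard actions.

\subsection{Higher cohomology and descent}

If $f$ has mean zero then, by exponential mixing, the series $\Pi f=\sum_a f\circ\alpha(a)$ defines a distribution, which vanishes when $f$ is a coboundary. Our first step is the converse. We cut $\RR^k$ into cones along the Lyapunov hyperplanes. Summation over a cone produces a primitive which is smooth in the directions that the cone does not expand. These primitives and their higher compatibilities form descent data over the fan, and we show that they descend to a smooth primitive. The use of exponential mixing together with wave front sets to obtain smoothness is due to Fisher, Kalinin and Spatzier \cite{FKS}.

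\subsection{Periodic orbits and theta functions}

The harder step is to show that periodic orbits detect $\Pi f$, since no closing lemma is available for this purpose. On a torus, as in \cite{Vee,KK1}, one separates the orbits of Fourier modes by congruences, and this is enough because a non-zero mode has trivial stabiliser. On a nilmanifold an infinite-dimensional representation may have an infinite stabiliser, even for an Anosov action (Example~\ref{ex:quartic}). The sum of a vector in such a representation over a typical periodic orbit is then automatically zero, and the remaining sums are periods of theta functions.

We show that these periods cannot all vanish by estimating a second moment over orbits of torsion points. The orders of the points are chosen so that the acting group of units has an unusually small image modulo them. Moduli with this property were used by Rohrlich \cite{Roh} to prove non-vanishing of $L$-functions, and we construct ours by the pigeonhole argument of \cite{APR}. We cannot exclude accidental congruences between units and other elements of small height. Instead we show that those elements generate a group of small rank, and bound their total contribution from below by positivity.

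\subsection{Summary}

Section~\ref{S:background} fixes notation and states the results that we quote. Section~\ref{S:descent} contains the descent argument. In Section~\ref{S:heis} we treat Heisenberg nilmanifolds. In Section~\ref{S:general} we reduce the general case to them, by an induction modelled on that of Kirillov \cite{Kir}, and deduce the main theorem. The appendices contain a lemma on wave front sets and the construction of the moduli.

\section{Background on nilmanifolds and cohomology}\label{S:background}

Functions are complex valued. We write $x\ll y$ for $|x|\le Cy$, and $|a|$ for a word length on a finitely generated abelian group.

\subsection{Actions on nilmanifolds}

A compact nilmanifold has the form $M=N(\RR)/\Gamma$, where $N$ is a unipotent algebraic group over $\QQ$ and $\Gamma\subset N(\QQ)$ is a lattice. We identify $N$ with its Lie algebra $\fn$. Subgroups and automorphisms of $N$ are always algebraic and defined over $\QQ$. By \cite{Par}, an automorphism of $M$ is ergodic exactly when none of its eigenvalues on $\fn/[\fn,\fn]$ is a root of unity.

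\begin{definition}
An action $\alpha$ of $A=\ZZ^k$ by automorphisms of $M$ is \emph{totally ergodic} if $\alpha(a)$ is ergodic for every $a\ne0$.
\end{definition}

\begin{example}\label{ex:quartic}
Let $K$ be a totally real quartic field with an involution, whose fixed field is the quadratic field $K_0$, and choose $\beta=-\bar\beta\neq0$. Give $\fn=K\oplus K_0$ the bracket $[x,y]=\Tr_{K/K_0}(\beta x\bar y)$, with centre $K_0$. A unit $\epsilon$ acts by $(x,z)\mapsto(\epsilon x,\epsilon\bar\epsilon z)$. This gives a totally ergodic Anosov action of $\ZZ^3$ in which a subgroup of rank two fixes the centre pointwise.
\end{example}

\begin{theorem}[\cite{GS}]\label{th:mixing}
If $\alpha$ is totally ergodic there is $\delta>0$ such that
\[
\ip{f\circ\alpha(a)}{g}\ll e^{-\delta|a|}\norm{f}_{C^1}\norm{g}_{C^1}
\]
for all $a\in A$ and all $f,g\in C^1(M)$ with $\int f=0$.
\end{theorem}

We also use the following extension of Chevalley's theorem on units.

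\begin{theorem}[{\cite[Chapter 4]{Seg}}]\label{th:closed}
A finitely generated abelian subgroup of $GL_n(\ZZ)$ is closed in the congruence topology.
\end{theorem}

Finally, suppose that a finitely generated abelian group $S$ acts on a lattice by semisimple operators, with kernel $S_1$, and let $\rho(s)$ be the spectral radius of $s$. Then
\begin{equation}\label{E:kronecker}
\dist(s,S_1)\ll1+\log\rho(s).
\end{equation}
Indeed, there are only finitely many algebraic integers of bounded degree with bounded conjugates. So the logarithms of the absolute values of the eigenvalues map $S/S_1$ with finite kernel onto a discrete group, and their sum is zero.

\subsection{Cohomology}

Let $V$ be a $\CC[A]$-module and let $\tau_i\in\CC[A]$ correspond to $a_i$. The Koszul complex is $\Lambda_j(V)=V\otimes\bigwedge^j\langle e_1,\dots,e_k\rangle$, with the differential $\partial$ determined by $\partial e_i=\tau_i-1$ and the Leibniz rule. Its homology is $H_j(A,V)\simeq H^{k-j}(A,V)$. We let $A$ act on $C^\infty(M)$ by composition. Then $C^\infty(M)=\CC\oplus C_0^\infty(M)$, where $C_0^\infty(M)$ consists of the functions of mean zero, and the first summand accounts for the constant cocycles. A cocycle of degree $k$ is a single function $f$, and it is a coboundary when $f\in\sum_i(\tau_i-1)C^\infty(M)$.

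\subsection{Rational points}

It is convenient to consider all finite covers of $M$ at once. Let $\bA=\RR\times\bA_f$ be the adeles of $\QQ$, let $\psi$ be the standard character of $\bA/\QQ$, and put $[N]=N(\bA)/N(\QQ)$, with its invariant probability measure. Fix a lattice $\mathfrak l\subset\fn(\QQ)$. For sufficiently divisible $m$ the set $U_m=m\mathfrak l\otimes\widehat\ZZ$ is a compact open subgroup of $N(\bA_f)$, and
\[
U_m\backslash[N]=N(\RR)/(N(\QQ)\cap U_m)
\]
is a finite cover of $M$. A function on $[N]$ has \emph{level} $m$ if it comes from this nilmanifold. Smooth functions always have a level. We write $\norm f_r$ for the $C^r$ norm defined by left translations and a basis of $\fn$, so that $\norm{f\circ b}_r\ll(1+\norm b)^r\norm f_r$ for an automorphism $b$.

A group of automorphisms which preserves $\mathfrak l$ preserves levels, and has finite orbits on $U_m\backslash N(\bA_f)$. So the following definition involves only finite averages.

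\begin{definition}
Let $A$ act by automorphisms $\alpha(a)$ preserving $\mathfrak l$. A continuous function $f$ on $[N]$ which has a level is \emph{null} for $A$ if $\avg_{a\in A}f(\alpha(a)y)=0$ for every $y\in N(\bA_f)$.
\end{definition}

If a function on $M$ sums to zero over all finite orbits then its pullback to $[N]$ is null. If $f$ is null for $A$ and $A'$ has finite index, then $\sum_{a\in A/A'}f\circ\alpha(a)$ is null for $A'$, for any choice of representatives.

For an abelian normal subgroup $E$ and a rational linear form $\xi$ on $E$ we put
\[
f_\xi(n)=\int_{[E]}f(ne)\,\psi(-\xi(e))\,de,\qquad n\in N(\bA).
\]
If the automorphism $b$ preserves $E$ then $(f\circ b)_\xi=f_{b\xi}\circ b$, where $b\xi=\xi\circ b^{-1}$. When $E$ is central we let $V(N,\xi)$ be the space of smooth functions on $[N]$ with $f=f_\xi$.

\section{Descent over the Lyapunov fan}\label{S:descent}

In this section $\alpha$ is totally ergodic, $V=C^\infty_0(M)$, and $\cD$ is the space of distributions of mean zero on $M$. Let $R_\infty$ be the $\CC[A]$-module of functions on $A$ of polynomial growth. By Theorem~\ref{th:mixing} there is a $\CC[A]$-bilinear map
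\begin{equation}\label{E:pairing}
R_\infty\times V\to\cD,\qquad \rho\cdot f=\sum_{a\in A}\rho(a)\,f\circ\alpha(a),
\end{equation}
and $\Pi f=1\cdot f$, where $1$ is the constant function.

\subsection{Series and distributions attached to a cone}

Write $\fn_\RR=\bigoplus_\chi\fn_\chi$ for the Lyapunov decomposition. Thus $\chi$ runs over a finite set of linear forms on $\RR^k$, and the norm of $\alpha(a)$ on $\fn_\chi$ is $\ll(1+|a|)^Ce^{\chi(a)}$. Consider the fan of closed cones cut out by the kernels of the non-zero $\chi$ and by the coordinate hyperplanes. Its cones are pointed, but need not be rational.

For a cone $\sigma$, let $R_\sigma\subset R_\infty$ consist of the functions supported within a bounded distance of $\sigma$. This is a ring under convolution, and $R_{\{0\}}=\CC[A]$. Trivialise the tangent bundle of $M$ by left translations and put
\[
\cD_\chi=\{\phi\in\cD:\WF(\phi)\text{ annihilates }\fn_\chi\},\qquad
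\cD_\sigma=\bigcap_{\chi\le0\text{ on }\sigma}\cD_\chi .
\]
These spaces are $A$-invariant and increase with $\sigma$, and $\cD_{\{0\}}=V$. We also put $\cD_\infty=\cD$.

\begin{lemma}\label{L:cones}
We have $R_\sigma\cdot V\subset\cD_\sigma$. If $\sigma\neq\{0\}$ then $\Lambda_\bullet(R_\sigma)$ is exact.
\end{lemma}

\begin{proof}
Let $\chi\le0$ on $\sigma$, $X\in\fn_\chi$ and $\rho\in R_\sigma$. Then $X^n(f\circ\alpha(a))=((\alpha(a)X)^nf)\circ\alpha(a)$. The function $(\alpha(a)X)^nf$ has mean zero, and its $C^1$ norm grows polynomially on the support of $\rho$. So $X^n(\rho\cdot f)$ lies in the dual of $C^1(M)$ for every $n$. By microlocal elliptic regularity $\WF(\rho\cdot f)$ annihilates $X$.

For the second assertion take an infinite simple edge path in $\ZZ^k$ which starts at $0$ and stays within a bounded distance of $\sigma$. Suitably oriented, it is an element $w\in\Lambda_1(R_\sigma)$ whose boundary is the unit of $R_\sigma$. Multiplication by $w$ is a contracting homotopy.
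\end{proof}

Orient the cones, giving those of dimension $k$ the orientation of $\RR^k$. Put $\cD^i=\bigoplus_{\dim\sigma=i}\cD_\sigma$ for $0\le i\le k$, and $\cD^{k+1}=\cD_\infty$. Let $d\colon\cD^i\to\cD^{i+1}$ be the cellular coboundary for $i<k$, and the sum of the components for $i=k$. Define $(R^\bullet,d)$ in the same way.

\begin{lemma}\label{L:exact}
The complex $0\to V=\cD^0\to\cD^1\to\dots\to\cD^{k+1}\to 0$ is exact in degrees at most $k$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:supple}, sums and intersections of the $\cD_\chi$ correspond to unions and intersections of closed conic sets. So these subspaces generate a distributive lattice. It follows \cite[Chapter 1, Proposition 7.1]{PP} that there is a vector space decomposition $\cD=\bigoplus_J\cD(J)$, indexed by the sets $J$ of exponents, with $\cD_\chi=\bigoplus_{J\not\ni\chi}\cD(J)$.

Each $\chi$ has constant sign on the relative interior of a cone. Hence $\cD_\sigma$ is the sum of those $\cD(J)$ for which the relative interior of $\sigma$ lies in the open convex set
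\[
O_J=\{v\in\RR^k:\chi(v)>0\text{ for all }\chi\in J\}.
\]
In degrees at most $k$, the summand of our complex indexed by $J$ therefore computes the compactly supported cohomology of $O_J$ with coefficients in $\cD(J)$. If $O_J$ is empty this summand is zero. Otherwise its cohomology is one copy of $\cD(J)$ in degree $k$, which the sum map detects.
\end{proof}

\subsection{Descent for cocycles}

\begin{proposition}\label{P:descent}
We have $H_j(A,V)=0$ for $j\ge1$. If $f\in V$ and $\Pi f=0$ then $f\in\partial\Lambda_1(V)$.
\end{proposition}

\begin{proof}
The differentials $d$ and $\partial$ commute. Let $w_0$ be the unit of $R^0=\CC[A]$. By Lemma~\ref{L:cones} we can choose successively $w_i\in\Lambda_i(R^i)$ with $\partial w_i=dw_{i-1}$ for $1\le i\le k$. Then $dw_k$ is a cycle in $\Lambda_k(R_\infty)$, that is, a constant function on $A$.

Let $z\in\Lambda_j(V)$ be a cycle, with $\Pi z=0$ if $j=0$. Using \eqref{E:pairing} and Lemma~\ref{L:cones}, form $z_i=w_i\wedge z\in\Lambda_{i+j}(\cD^i)$. Then $z_0=z$ and $\partial z_i=dz_{i-1}$. Moreover $dz_k=0$: if $j\ge1$ this is because $\Lambda_{k+j}=0$, and if $j=0$ it is because $dz_k$ is a multiple of $\Pi z$.

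We now find $v_i\in\Lambda_{i+j+1}(\cD^i)$ with $d(z_i-\partial v_i)=0$ by descending induction, starting from $v_k=0$. Given $v_i$ with $i\ge1$, Lemma~\ref{L:exact} provides $v_{i-1}$ with $dv_{i-1}=z_i-\partial v_i$, and then
\[
d(z_{i-1}-\partial v_{i-1})=\partial z_i-\partial(z_i-\partial v_i)=0.
\]
Since $d$ is injective on $\cD^0=V$, we end with $z=\partial v_0$ and $v_0\in\Lambda_{j+1}(V)$.
\end{proof}

\section{Periodic orbits on Heisenberg nilmanifolds}\label{S:heis}

\subsection{Theta functions}\label{SS:theta}

Let $K=K_1\times\dots\times K_l$ be a product of number fields, each with a non-trivial involution $x\mapsto\bar x$, and let $\cO$ be its maximal order. Choose $\beta\in K^\times$ with $\bar\beta=-\beta$. Let $W$ be the rational vector space $K$ with the symplectic form $\omega(x,y)=\Tr_{K/\QQ}(\beta x\bar y)$. In this section $N=W\times\mathbb G_a$ is the Heisenberg group with product
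\[
(w,z)(w',z')=(w+w',z+z'+\tfrac12\omega(w,w')),
\]
and $V$ is the space of smooth functions on $[N]$ with central character $\psi$. We write $w$ for $(w,0)$. The group $T=\{b\in K:b\bar b=1\}$ acts on $N$ by $b(w,z)=(bw,z)$, and hence unitarily on $V$. The height of $b$ is $H(b)=\prod_v\max(1,|b|_v)$, where $v$ runs over the normalised absolute values of all the $K_i$.

For $w\in W(\bA)$ put $(\pi(w)F)(n)=F(wn)$ and $m_F(w)=\ip{\pi(w)F}{F}$. The operators $\pi(w)$ and $\pi(w')$ commute up to the factor $\psi(\pm\omega(w,w'))$. Since $F$ has a level and is smooth, it follows that $m_F(w)$ vanishes unless $w_f$ lies in a compact set, and decreases rapidly in $w_\infty$. For $\lambda\in K$ the operator $\pi(\lambda)$ is multiplication by $\psi(\omega(\lambda,\cdot))$. So the function $F\overline G$ on $[W]$ has the Fourier series
\begin{equation}\label{E:fourier}
(F\overline G)(w)=\sum_{\lambda\in K}\ip{\pi(\lambda)F}{G}\,\psi(-\omega(\lambda,w)).
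\end{equation}

\begin{lemma}\label{L:decay}
For fixed $F,G\in V$ we have $\ip{F\circ b}{G}\ll H(b)^{-1/2}$ for $b\in T$.
\end{lemma}

\begin{proof}
Put $\Phi=F\overline G$. By \eqref{E:fourier} and Parseval's identity,
\[
\sum_{\lambda\in K}(m_F\overline{m_G})(\lambda+w)=\int_{[W]}\Phi(w+x)\overline{\Phi(x)}\,dx .
\]
Integrating over $w\in[W]$ gives $\int_{W(\bA)}m_F\overline{m_G}=|\ip FG|^2$. Now replace $F$ by $F\circ b$, noting that $m_{F\circ b}(w)=m_F(bw)$. Both $|m_F|$ and $|m_G|$ are bounded by a multiple of $\prod_v\phi_v(w_v)$, where $0\le\phi_v\le1$ is integrable, and is the characteristic function of $\cO_v$ for almost all $v$. The result follows from $\int\phi_v(bw)\phi_v(w)\,dw\le\min(1,|b|_v^{-1})\int\phi_v$.
\end{proof}

We now fix $F\in V$; implied constants may depend on $K$, $\beta$ and $F$. Put $\kappa(b)=\ip{F\circ b}{F}$. Choose an even integer $\nu$ such that $F$ is fixed by $\pi(\nu\widehat\cO)$, the function $m_F$ is supported where $w_f\in\nu^{-1}\widehat\cO$, the $\omega$-dual of $\cO$ lies in $\nu^{-1}\cO$, and $\cO\otimes\ZZ_p$ is self-dual for $p\nmid\nu$. Let $T_0=T\cap\cO[1/\nu]^\times$, a finitely generated group.

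The elements of $T$ are units at the primes with $\fp=\bar\fp$. For a subgroup $B\subset T$, let $\cP(B)$ contain one prime from each pair $\fp\ne\bar\fp$, not dividing $\nu$, at which some element of $B$ fails to be a unit.

\begin{lemma}\label{L:positive}
There is a constant $C$ such that, whenever $P=|\cP(B)|$ is finite,
\[
\sum_{b\in B}H(b)^{-1/4}\ll e^{CP}\qquad\text{and}\qquad
\sum_{b\in B}\kappa(b)\ge e^{-C\sqrt P}\sum_{b\in B\cap T_0}\kappa(b)\ge0 .
\]
\end{lemma}

\begin{proof}
Since $|b|_v|b|_{\bar v}=1$ we have $\log H(b)=\frac12\sum_v\bigl|\log|b|_v\bigr|$. The map $b\mapsto(\log|b|_v)_{v\mid\nu\infty}$ sends $T_0$ with finite kernel onto a discrete group. So the sum of $H^{-1/4}$ over a coset $bT_0$, with $b\in B$, is $\ll\prod_{\fp\in\cP(B)}\Nm\fp^{-|v_\fp(b)|/4}$. Summing over the valuations gives the first assertion.

For $\fp\in\cP(B)$, the Heisenberg group of $K_\fp\oplus K_{\bar\fp}$ has its Schr\"odinger representation on $L^2(K_\fp)$. The vectors fixed by $\cO_\fp\oplus\cO_{\bar\fp}$ are the multiples of the characteristic function of $\cO_\fp$, and the automorphism $b$ is implemented by a unitary dilation (see \cite{Wei}). By the Stone--von Neumann theorem and Schur's lemma, the completion of $V$ is the tensor product of these representations of $T$ with one further unitary representation, and $F$ is a pure tensor. Hence on $B$ we have $\kappa=\kappa'\,\Xi$, where $\kappa'$ is positive definite and
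\[
\Xi(b)=\prod_{\fp\in\cP(B)}r_\fp^{|v_\fp(b)|},\qquad r_\fp=\Nm\fp^{-1/2}.
\]
The Fourier transform of $n\mapsto r^{|n|}$ is the Poisson kernel, which is at least $(1-r)/(1+r)$. So $\Xi-\theta1_{T_0}$ is positive definite on $B$ for $\theta=\prod_\fp(1-r_\fp)/(1+r_\fp)$, and therefore so is
\[
\kappa'(\Xi-\theta1_{T_0})=\kappa-\theta\kappa1_{T_0}.
\]
The function $\kappa1_{T_0}$ is positive definite too. Both functions are summable by Lemma~\ref{L:decay}, so both have non-negative sum. Finally $\sum_\fp r_\fp\ll\sum_{j\le P}j^{-1/2}\ll\sqrt P$, which gives $\theta\ge e^{-C\sqrt P}$.
\end{proof}

\subsection{Correlations on torsion points}

Call an ideal $\fq\subset\cO$ \emph{split} if it is a product of primes lying over distinct rational primes $p\nmid\nu$, each of which splits completely in every $K_i$. Write $\fq_i$ for its component in $K_i$, and put $q_i=\Nm\fq_i$ and $Q=\min_iq_i$. If $\fp\mid\fq$ then $K_\fp=\QQ_p$ is an isotropic line, dual to $K_{\bar\fp}$. Thus $F$ restricts to a function on the finite group
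\[
L_\fq=\bigoplus_{\fp\mid\fq}\fp^{-1}\cO_\fp/\cO_\fp .
\]
Let $L_\fq^\times$ be the set of elements all of whose components are non-zero. For $t\in(\cO/\fq)^\times$ define
\[
I_\fq(t)=\avg_{y\in L_\fq}F(ty)\overline{F(y)},\qquad
I^\times_\fq(t)=\avg_{y\in L^\times_\fq}F(ty)\overline{F(y)} .
\]
The notation $b\equiv t\pmod\fp$ includes the requirement that $b$ be a unit at $\fp$. We first show that a large correlation comes from an element of small height.

\begin{lemma}\label{L:inverse}
There is $c>0$ with the following property. If $|I_\fq(t)|\ge1/Y$ and $1\le Y^2\le cQ$, then there are $b\in T$ and $\fd\mid\fq$ with $H(b)\ll Y^2$, $\Nm\fd\ll Y^2$ and $b\equiv t\pmod{\fq/\fd}$.
\end{lemma}

\begin{proof}
Since $L_\fq$ is isotropic,
\[
|I_\fq(t)|^2=\avg_{h,y\in L_\fq}\bigl(\pi(th)F\cdot\overline F\bigr)(ty)\;\overline{\bigl(\pi(h)F\cdot\overline F\bigr)(y)} .
\]
Expand the two factors by \eqref{E:fourier}, with indices $\lambda'$ and $\lambda$. The coefficients have absolute values $|m_F(\lambda'+th)|$ and $|m_F(\lambda+h)|$. If they are non-zero then $\lambda,\lambda'\in(\nu\fq)^{-1}$, and their images in $L_\fq$ are $-h$ and $-th$. The average over $y$ vanishes unless $t\bar\lambda'\equiv\bar\lambda\pmod\fq$. So for every $r$
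\[
|I_\fq(t)|^2\ll\frac1{\Nm\fq}\sum_{(\lambda,\lambda')\in\cL}(1+|\lambda|+|\lambda'|)^{-r},
\]
where $\cL$ is the $\cO$-module of pairs in $(\nu\fq)^{-1}$ satisfying
\[
\lambda'-t\lambda\in\cO_\fp,\qquad t\bar\lambda'-\bar\lambda\in\fp\cO_\fp\qquad(\fp\mid\fq).
\]

We have $\cL=\bigoplus\cL_i$. The lattice $\cL_i$ has index $q_i^2$ in $(\nu\fq_i)^{-1}\oplus(\nu\fq_i)^{-1}$, so its covolume is independent of $\fq$. Let $n_i=[K_i:\QQ]$ and let $\mu_i$ be the length of a shortest non-zero vector of $\cL_i$. As $\cL_i$ is a module of rank two over the integers of $K_i$, its first $n_i$ successive minima are comparable with each other, and so are the last $n_i$. By Minkowski's theorem they are comparable with $\mu_i$ and $\mu_i^{-1}$ respectively. A ball of radius $\rho\ge1$ about the origin therefore contains $\ll\rho^{2n_i}\mu_i^{-n_i}$ points of $\cL_i$. Hence
\[
Y^{-2}\ll\prod_i(q_i\mu_i^{n_i})^{-1}.
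\]
Non-zero elements of $(\nu\fq_i)^{-1}$ have norm $\gg1/q_i$, so $q_i\mu_i^{n_i}\gg1$ for every $i$. It follows that $\mu_i^{n_i}\ll Y^2/q_i\le c$ for every $i$.

Let $(\lambda,\lambda')\in\cL$ have these shortest vectors as its components. The element
\[
\lambda'\bar\lambda'-\lambda\bar\lambda=(\lambda'-t\lambda)\bar\lambda'+\lambda(t\bar\lambda'-\bar\lambda)
\]
is integral at each $\fp\mid\fq$, and by symmetry at $\bar\fp$. So it belongs to $\nu^{-2}\cO$, and it is zero if $c$ is small enough. Thus $\lambda$ is invertible and $b=\lambda'/\lambda\in T$. By the product formula,
\[
H(b)=\prod_v\max(|\lambda|_v,|\lambda'|_v)\ll\prod_iq_i\mu_i^{n_i}\ll Y^2 .
\]
The integral ideal $\lambda\nu\fq$ also has norm $\ll Y^2$. If $\fp\mid\fq$ does not divide it then $v_\fp(\lambda)=-1$, and so $b\equiv t\pmod\fp$.
\end{proof}

\begin{lemma}\label{L:evaluate}
There is a constant $C_1$ with the following property. Let $b\in T$, and let $\fd$ be the product of the $\fp\mid\fq$ at which $b\equiv t$ fails. Then
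\[
I_\fq^\times(t)=\begin{cases}\kappa(b)&\text{if }\fd=\cO\\0&\text{otherwise}\end{cases}
\quad+\ O\bigl((H(b)\Nm\fd)^{C_1}Q^{-1/2}\bigr).
\]
\end{lemma}

\begin{proof}
Write $y=y_0+y'$ with $y_0\in L^\times_\fd$ and $y'\in L^\times_{\fq/\fd}$. Then $F(ty)\overline{F(y)}=(F_1\overline{F_2})(y')$, where
\[
F_1=(\pi(ty_0)F)\circ b,\qquad F_2=\pi(y_0)F .
\]
Both functions are fixed by $\pi(D\widehat\cO)$ for some positive integer $D\le\nu H(b)\Nm\fd$, and by $\pi(\cO_\fp)$ for $\fp\mid\fq/\fd$. Their $C^r$ norms are $\ll H(b)^r$. So the Fourier coefficients of $F_1\overline{F_2}$ are $\ll H(b)^r(1+|\lambda|)^{-r}$, and are supported on those $\lambda\in(\nu D)^{-1}\cO$ for which $\bar\lambda$ is integral at $\fq/\fd$.

The average of $\psi(-\omega(\lambda,y'))$ over $y'$ is the product of $-1/(\Nm\fp-1)$ over the $\fp\mid\fq/\fd$ at which $\bar\lambda$ is a unit. If $\lambda_i\ne0$, the remaining primes of $\fq/\fd$ in $K_i$ divide $\nu D\bar\lambda_i$. As $p-1\ge\sqrt p$ for odd $p$, the average is then
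\[
\ll\bigl(D(1+|\lambda|)\bigr)^{n_i}(Q/\Nm\fd)^{-1/2}.
\]
Summing over $\lambda\ne0$, with $r$ large and fixed, we find that $I^\times_\fq(t)$ equals $\avg_{y_0}\ip{F_1}{F_2}$ up to the stated error. If $\fd=\cO$ this is $\kappa(b)$.

Suppose that $\fp\mid\fd$. The functions $F_1$ and $F_2$ are eigenvectors of $\pi(\cO_{\bar\fp}\cap b^{-1}\cO_{\bar\fp})$, with the characters given by pairing with $b^{-1}ty_0$ and with $y_0$. They are therefore orthogonal unless the $\fp$-component of $(t-b)y_0$ lies in $b\cO_\fp+\cO_\fp$. As $v_\fp(y_0)=-1$, this would mean $v_\fp(t-b)\ge1+\min(0,v_\fp(b))$. That forces $b\equiv t\pmod\fp$, which is excluded.
\end{proof}

\begin{proposition}\label{P:correlation}
There is $\delta>0$ such that the following holds for every split ideal with $Q$ sufficiently large and $\max_iq_i\le Q^2$. For each $t\in(\cO/\fq)^\times$ there is at most one $b\in T$ with $b\equiv t\pmod\fq$ and $H(b)\le Q^{5\delta}$. If there is one then $I_\fq^\times(t)=\kappa(b)+O(Q^{-\delta})$, and otherwise $I^\times_\fq(t)=O(Q^{-\delta})$.
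\end{proposition}

\begin{proof}
Take $\delta<1/20$ with $10C_1\delta<1/4$. If $b\equiv b'\pmod\fq$ and $b_i\ne b_i'$, the product formula gives $q_i\ll H(b)H(b')$. This proves uniqueness. When $b$ exists, Lemma~\ref{L:evaluate} gives the formula.

It remains to show that $b$ exists if $|I^\times_\fq(t)|\ge Q^{-\delta}$. By inclusion and exclusion,
\[
I^\times_\fq(t)=\frac{|L_\fq|}{|L_\fq^\times|}\sum_{\fe\mid\fq}\frac{\pm1}{\Nm\fe}\,I_{\fq/\fe}(t).
\]
The first factor and the number of terms are each at most the number of divisors of $\Nm\fq\le Q^{2l}$, which is $Q^{o(1)}$. So some $\fe$ has $|I_{\fq/\fe}(t)|\ge Q^{-2\delta}\Nm\fe$. In particular $\Nm\fe\ll Q^{2\delta}$, since $F$ is bounded. Apply Lemma~\ref{L:inverse} to $\fq/\fe$ with $Y=Q^{2\delta}$. We obtain $b$ with $H(b)\ll Q^{4\delta}$, for which the ideal $\fd$ of Lemma~\ref{L:evaluate} has norm $\ll Q^{6\delta}$. The error term in that lemma is $O(Q^{-1/4})$, so we must have $\fd=\cO$.
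\end{proof}

\subsection{The second moment}

\begin{theorem}\label{th:heis}
Let $S$ be a subgroup of $T\cap\cO^\times$. If $F\in V$ is null for $S$ then $\sum_{s\in S}\ip{F\circ s}{G}=0$ for every $G\in V$.
\end{theorem}

\begin{proof}
The series converges absolutely by Lemmas~\ref{L:decay} and \ref{L:positive}, and it defines a positive semidefinite Hermitian form on $V$. So it is enough to show that $\sigma=\sum_{s\in S}\kappa(s)$ is zero. Suppose that $\sigma>0$.

We begin by choosing the modulus. There is a finite set $\Sigma\subset T_0\setminus S$ such that the sum of $|\kappa|$ over $T_0\setminus(S\cup\Sigma)$ is less than $\sigma/2$. As $T_0/S$ is finitely generated, $\Sigma$ misses $ST_0^n$ for some $n$. Applying Lemma~\ref{L:chevalley} to each factor of $T_0$ gives a split ideal $\fq_0$ such that every element of $T_0$ congruent to $1$ modulo $\fq_0$ lies in $T_0^n$.

Let $z$ be large. Apply Lemma~\ref{L:smooth} to a Galois field containing all the $K_i$. It gives $z^4$ primes, each at most $e^z$. Sharing some of them among the fields $K_i$, we obtain a split multiple $\fq$ of $\fq_0$ with
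\[
z^3\le\log q_i\le2z^3\qquad(1\le i\le l),
\]
such that $(\cO/\fq)^\times$ has exponent $\ll e^{4z}$. Since $S$ is finitely generated, its image $S_\fq$ in this group satisfies
\begin{equation}\label{E:small}
|S_\fq|\le e^{C_2z},
\end{equation}
with $C_2$ independent of $z$.

Let $B_\fq$ be the group of $b\in T$ which are congruent modulo $\fq$ to an element of $S$. Since $F$ is null, $\sum_{t\in S_\fq}I^\times_\fq(t)=0$. So Proposition~\ref{P:correlation} gives
\begin{equation}\label{E:moment}
\sum_{b\in B_\fq,\ H(b)\le Q^{5\delta}}\kappa(b)\ll e^{C_2z}Q^{-\delta},
\end{equation}
and this sum has at most $e^{C_2z}$ terms.

Let $\tau\ge1$ be a constant, to be fixed below. Call $b\in B_\fq$ \emph{small} if $H(b)\le e^{\tau z}$, and let $B$ be generated by $S$ and the small elements. We claim that, for large $z$, there are fewer than $j=\lceil2C_2z\rceil$ multiplicatively independent small elements. Otherwise the products of subsets of $j$ of them would be $2^j>e^{C_2z}$ distinct elements of $B_\fq$, of height at most $e^{\tau zj}\le Q^{5\delta}$, which is too many. Now a maximal independent set of small elements involves all the primes of $\cP(B)$, and each small element involves $O(\tau z)$ primes. Hence
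\[
|\cP(B)|\ll\tau z^2 .
\]

We compare \eqref{E:moment} with the sum of $\kappa$ over $B$. By Lemma~\ref{L:decay}, the terms of \eqref{E:moment} outside $B$ contribute $\ll e^{C_2z-\tau z/2}$. By Lemmas~\ref{L:decay} and \ref{L:positive}, the elements of $B$ of height greater than $Q^{5\delta}$ contribute $\ll Q^{-\delta}e^{O(\tau z^2)}$. As $Q\ge e^{z^3}$, we get
\[
\sum_{b\in B}\kappa(b)\ll e^{(C_2-\tau/2)z}
\]
for fixed $\tau$ and large $z$.

On the other hand $S\subset B\cap T_0\subset ST_0^n$, so the sum of $\kappa$ over $B\cap T_0$ is at least $\sigma/2$. By Lemma~\ref{L:positive},
\[
\sum_{b\in B}\kappa(b)\ge\tfrac12\sigma\,e^{-C_3\sqrt\tau\,z},
\]
with $C_3$ independent of $\tau$ and $z$. Fix $\tau$ with $\tau/2>C_2+C_3\sqrt\tau$. Letting $z\to\infty$ gives a contradiction.
\end{proof}

\section{Periodic orbits on general nilmanifolds}\label{S:general}

\subsection{Separation of central characters}

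When the action has Jordan blocks, summing a Fourier coefficient over an orbit of characters need not produce a smooth function. We therefore keep track of the Jordan decomposition, and work with a slightly larger class of functions.

\begin{definition}
A \emph{Jordan datum} $(N,S,A,u)$ consists of:
\begin{enumerate}
\item a finitely generated abelian group $S$ acting on $N$ by semisimple automorphisms;
\item a subgroup $A\subset S$; and
\item a homomorphism $u$ from $A$ to the automorphisms of $N$, whose values are unipotent and commute with $S$.
\end{enumerate}
We require that $S$ and $u(A)$ preserve a common lattice, and we let $A$ act by $\alpha(a)=a\,u(a)$. The word \emph{invariant} refers to both $S$ and $u(A)$. A function on $[N]$ is \emph{admissible} if it has the form
\[
f=\sum_{c\in S}h_c\circ c,
\]
where the $h_c$ are smooth of one level and, for each $r$, the norms $\norm{h_c}_r$ decrease faster than any power of $|c|$. It is \emph{of type} $\xi$ if the $h_c$ can be taken in $V(N,\xi)$.
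\end{definition}

Note that $\norm{u(a)}$ grows polynomially. Admissible functions remain admissible when they are composed with $\alpha(a)$, or when $S$ is replaced by a subgroup of finite index.

Let $E$ be an invariant central subgroup and $\xi$ a rational linear form on $E$. Write $S_\xi$ for its stabiliser in $S$, and $A_\xi$ for its stabiliser under $\alpha$. By the Jordan decomposition, $A_\xi$ consists of the $a\in A\cap S_\xi$ with $u(a)\xi=\xi$.

\begin{proposition}\label{P:separation}
Let $f$ be admissible and null for $A$, and choose coset representatives of minimal length for $A/A_\xi$. Then the series
\[
f^\xi=\sum_{a\in A/A_\xi}(f\circ\alpha(a))_\xi
\]
converges absolutely and uniformly. Its sum is admissible of type $\xi$ for $(N,S_\xi,A_\xi,u)$, and is null for $A_\xi$.
\end{proposition}

\begin{proof}
The coefficients $f_\eta$ vanish for $\eta$ outside an invariant lattice $\cL$, which we may take to contain $\xi$. For smooth $h$ we have $\norm{h_\eta}_r\ll(1+|\eta|)^{-j}\norm h_{r+j}$ for all $j$. So $\sum_\eta\norm{f_\eta}_0<\infty$, which gives the convergence.

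Next we prove admissibility. The span of the orbit of $\xi$ under $S$ and $u(A)$ is a cyclic module over a commutative algebra. So the norm of an operator $b=s\,u(a)$ on it is $\ll|b\xi|$. As $b$ preserves a lattice, the norms of $b^{-1}$, $s^{\pm1}$ and $u(a)$ on this span are bounded by a power of $2+|b\xi|$. For $c\in S$ and a representative $a$, put
\[
\Theta=(1+|c|)(2+|c\alpha(a)\xi|).
\]
By \eqref{E:kronecker} we can write $ca=ts_1$ with $s_1\in S_\xi$ and $|t|\ll\log\Theta$. On the same span $a\mapsto\log u(a)$ is additive with discrete image, so $a$ is within $O(\Theta^C)$ of its kernel. The intersection of that kernel with $S_\xi$ is $A_\xi$. By minimality $|a|\ll\Theta^C$, and hence $|s_1|\ll\Theta^C$. Now
\[
(h_c\circ c\alpha(a))_\xi=\bigl((h_c)_{c\alpha(a)\xi}\circ u(a)t\bigr)\circ s_1 .
\]
The function in the large brackets lies in $V(N,\xi)$. Each of its $C^r$ norms decreases faster than any power of $\Theta$, because $\norm{u(a)t}$ is bounded by a fixed power of $\Theta$. Collecting the terms with the same $s_1$ shows that $f^\xi$ is admissible.

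For the last assertion, let $A_m$ be the stabiliser of $\xi$ modulo $m\cL$, and let $m$ tend to infinity through the factorials. We need two facts.
\begin{enumerate}
\item If $\eta\in\cL\setminus\alpha(A)\xi$ then $\eta\notin\alpha(A)\xi+m\cL$ for large $m$.
\item If $A'\subset A$ has finite index then $A_m\subset A_\xi A'$ for large $m$.
\end{enumerate}
To see these, let $\cL_0$ be the intersection of $\cL$ with the span of $\alpha(A)\xi$. Evaluation at $\xi$ identifies the rational algebra generated by $\alpha(A)$ on this span with the span itself. So if $\alpha(a_j)\xi\to\eta$ in $\cL\otimes\widehat\ZZ$, then $\alpha(a_j)$ converges in the congruence topology to an element of $GL(\cL_0)$ which takes $\xi$ to $\eta$. Theorem~\ref{th:closed} gives (1). The same theorem shows that the image of $A'$ is closed, hence open, in the image of $A$, and taking $\eta=\xi$ gives (2).

Fix $y\in N(\bA_f)$. Write down the null condition at the points $ye$, and average it against $\psi(-\xi(e))$ as $e$ runs over the annihilator of $m\cL$ in $E(\bA_f)$. This gives
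\[
\sum_{\eta\in\cL}[A:A_m]\avg_{a\in A}\Bigl(1_{\eta\equiv\alpha(a)\xi\ (m\cL)}\,f_\eta(\alpha(a)y)\Bigr)=0 .
\]
The term indexed by $\eta$ is bounded by $\norm{f_\eta}_0$. By (1) it is eventually zero unless $\eta=\alpha(b)\xi$ for a representative $b$. In that case it equals $\avg_{a\in A_m}f_\eta(\alpha(ba)y)$, and by (2) we may replace $A_m$ by $A_\xi$ for large $m$. Dominated convergence now gives $\avg_{a\in A_\xi}f^\xi(\alpha(a)y)=0$.
\end{proof}

\subsection{Reduction to Heisenberg groups}

Let $\zeta\ne0$ be an invariant rational linear form on an invariant central subgroup $Z$. We say that $S$ \emph{mixes} $V(N,\zeta)$ if, for each level, there are $\delta>0$ and $r$ such that
\[
\ip{h\circ s}{g}\ll e^{-\delta|s|}\norm h_r\norm g_r\qquad(s\in S)
\]
for all $h,g\in V(N,\zeta)$ of that level. In this case, for $f$ admissible of type $\zeta$, the series
\[
\Pi_A(f,g)=\sum_{a\in A}\ip{f\circ\alpha(a)}{g}=\sum_{a\in A}\sum_{c\in S}\ip{(h_c\circ u(a))\circ ca}{g}
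\]
converges absolutely, and at each level it is continuous in $g$ for the smooth topology.

\begin{proposition}\label{P:induction}
Suppose that $S$ mixes $V(N,\zeta)$. If $f$ is admissible of type $\zeta$ and null for $A$, then $\Pi_A(f,g)=0$ for all $g\in V(N,\zeta)$.
\end{proposition}

\begin{proof}
We use induction on $\dim N$. If $\dim N=1$ then $A$ acts trivially, so $f=0$. Otherwise there are three cases.

\smallskip
\emph{Case 1: the centre $E$ of $N$ has dimension at least two.} Expanding $g$ in a Fourier series along $E$, we may assume that $g=g_\xi$, where $\xi$ extends $\zeta$. Then $\Pi_A(f,g)=\Pi_{A_\xi}(f^\xi,g)$. Both functions descend to $[N/\ker\xi]$, and $S_\xi$ mixes $V(N,\xi)\subset V(N,\zeta)$. So the result follows from Proposition~\ref{P:separation} and the inductive hypothesis.

\smallskip
In the remaining cases $Z$ is the whole centre, and we identify it with $\mathbb G_a$ by $\zeta$.

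\smallskip
\emph{Case 2: there is an invariant abelian subgroup $E\supsetneq Z$ with $[N,E]\subset Z$.} Its centraliser $N_1$ is a proper invariant normal subgroup, and the commutator pairs $N/N_1$ perfectly with $E/Z$. By semisimplicity we can choose an $S$-invariant extension $\eta$ of $\zeta$ to $E$, and an $S$-invariant complement $\fc$ to $\fn_1$ in $\fn$, both rational. Let $S_1$ be the kernel of the action of $S$ on $\fc$.

For $\gamma\in N(\QQ)$ we have $h_\eta(n\gamma)=h_{\gamma\eta}(n)$, where $\gamma\eta=\eta\circ\Ad\gamma^{-1}$. The group $N(\QQ)/N_1(\QQ)$ acts simply transitively on the extensions of $\zeta$ to $E$. For $h\in V(N,\zeta)$ and $x\in\fc(\bA)$, define $h[x]\in V(N_1,\eta)$ by $h[x](n_1)=h_\eta(\exp(x)n_1)$. Then Parseval's identity and unfolding give the first of the formulas
\begin{equation}\label{E:model}
\ip hg=\int_{\fc(\bA)}\ip{h[x]}{g[x]}\,dx,\qquad (h\circ s)[x]=h[sx]\circ s,
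\end{equation}
and the second is immediate.

Left translation by $e\in E(\bA)$ multiplies $h[x]$ by $\psi(\eta(e)-[x,e])$. So, at a fixed level, $h[x]$ vanishes unless $x_f$ lies in a fixed compact set, and the $h[x]$ have a common level. Differentiation along $E(\RR)$ multiplies $h[x]$ by arbitrary affine functions of $x_\infty$, while $\Ad\exp(x_\infty)$ is polynomial in $x_\infty$. Hence for all $r$ and $j$ there is $r'$ with
\begin{equation}\label{E:schwartz}
\norm{h[x]}_r\ll(1+|x_\infty|)^{-j}\norm h_{r'} .
\end{equation}
Conversely, fix a non-zero $\phi\in C_c^\infty(\fc(\bA))$. For $v\in V(N_1,\eta)$, sum the right translates of the function $\exp(x)n_1\mapsto\phi(x)v(n_1)$ over $N(\QQ)/N_1(\QQ)$. This gives $h\in V(N,\zeta)$ with $h[x]=\phi(x)v$ and $\norm h_r\ll\norm v_r$, whose level depends only on that of $v$. By \eqref{E:model}, it follows that $S_1$ mixes $V(N_1,\eta)$.

Let $\varrho(x)$ be the smallest of the norms of the components of $x_\infty$ in the joint eigenspaces of $S$ on $\fc\otimes\CC$. Then $\varrho^{-1/2}$ is locally integrable. Write $s=ts_1$ with $s_1\in S_1$ and $|t|$ minimal. By \eqref{E:kronecker} we have $|tx_\infty|\gg\varrho(x)e^{c|t|}$ for some $c>0$. Mixing and the trivial bound give
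\[
\ip{(h\circ s)[x]}{g[x]}\ll\min\bigl(1,e^{C|t|-\delta|s_1|}\bigr)\norm{h[tx]}_r\norm{g[x]}_r .
\]
Bound the minimum by a small positive power of its second entry, and use \eqref{E:schwartz}, which gives $\norm{h[tx]}_r\ll\varrho(x)^{-1/2}e^{-c|t|/2}\norm h_{r'}$. For some $\delta'>0$ and any $j$ we obtain
\[
\ip{(h\circ s)[x]}{g[x]}\ll e^{-\delta'|s|}\varrho(x)^{-1/2}(1+|x_\infty|)^{-j}\norm h_{r'}\norm g_{r'} .
\]
Apply this with $h=h_c\circ u(a)$ and $s=ca$. It shows that
\[
D(x)=\sum_{a\in A}\ip{(f\circ\alpha(a))[x]}{g[x]}
\]
converges absolutely and is continuous where $\varrho>0$, and that $\Pi_A(f,g)=\int D(x)\,dx$. It is therefore enough to prove that $D(x)=0$ when $\varrho(x)>0$ and $x_\infty$ is rational.

For such an $x$ write $\exp(x)=y\gamma$, where $\gamma\in N(\QQ)$ has real component $\exp(x_\infty)$ and $y\in N(\bA_f)$. Put $\xi=\gamma\eta$, and let $(Rh)(n_1)=h(yn_1)$, a function on $[N_1]$. Then $h[x](n_1)=(Rh)_\xi(\gamma n_1\gamma^{-1})$. Let $m$ be the level of $f$. Choose subgroups $S'\subset S$ and $A'\subset A\cap S'$ of finite index such that $S'$ and $u(A')$ fix $U_my$. On functions of level $m$, the operator $R$ commutes with these automorphisms. So
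\[
f_1=R\Bigl(\sum_{a\in A/A'}f\circ\alpha(a)\Bigr)
\]
is admissible for $(N_1,S',A',u)$ and null for $A'$. Since $\varrho(x)>0$, the stabiliser of $\xi$ in $S$ is $S_1$. This group fixes $\gamma$, so conjugation by $\gamma$ shows that it mixes $V(N_1,\xi)$. Rearranging the series, we get
\[
D(x)=\Pi_{A'_\xi}\bigl(f_1^\xi,(Rg)_\xi\bigr).
\]
This is zero by Proposition~\ref{P:separation} and the inductive hypothesis for $N_1$.

\smallskip
\emph{Case 3: there is no such $E$.} Let $N_2$ be the second centre of $N$. The commutator gives an alternating form $\omega$ on $W=N_2/Z$, and by assumption $W$ has no non-zero invariant isotropic subspace. In particular $\omega$ is non-degenerate, so $N$ is the product of $N_2$ and its centraliser. The image of this centraliser in $N/Z$ is a normal subgroup which meets the centre trivially, so it is trivial. Thus $N=N_2$ is the Heisenberg group of $W$, and we can choose the splitting $N=W\times\mathbb G_a$ to be $S$-invariant.

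We claim that $u$ is trivial. If the fixed space $W_0$ of $u(A)$ were proper, then $W_0^\perp$ would contain a non-zero fixed vector, and $W_0\cap W_0^\perp$ would be a non-zero invariant isotropic subspace. So $u(a)(w,z)=(w,z+\omega(w_a,w))$ for some $w_a$. This vector is fixed by $S$, so it spans an invariant isotropic subspace and must be zero.

Every irreducible $S$-submodule of $W$ is non-degenerate, so $W$ is an orthogonal sum of irreducible modules $W_i$. The image of $\QQ[S]$ in the endomorphisms of $W_i$ is a field $K_i$, over which $W_i$ has dimension one. Taking adjoints is an involution of $K_i$ with $\bar s=s^{-1}$. It is non-trivial, since otherwise $S$ would act by $\pm1$ and $W_i$ would be a line. We are therefore in the situation of Section~\ref{SS:theta}, with $S$ acting through $T\cap\cO^\times$. The kernel of this action is finite because $S$ mixes.

Let $\chi$ be a character of $S$ of finite order which is trivial on $A$, and put $f_\chi=\sum_c\overline{\chi(c)}h_c\in V(N,\zeta)$. For $y\in N(\bA_f)$ we have
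\[
\avg_{s\in S}\chi(s)f_\chi(sy)=\avg_{s\in S}\chi(s)f(sy)=0 .
\]
So $\sum_{s\in S/\ker\chi}\chi(s)f_\chi\circ s$ is null for $\ker\chi$, and Theorem~\ref{th:heis} gives
\[
\sum_{s\in S}\chi(s)\ip{f\circ s}{g}=\sum_{s\in S}\chi(s)\ip{f_\chi\circ s}{g}=0 .
\]
The left side is continuous in $\chi$, so it vanishes for all characters of $S/A$. Integrating over these characters gives $\Pi_A(f,g)=0$.
\end{proof}

\subsection{The Katok--Katok conjecture}

We can now combine the two halves of the argument.

\begin{theorem}\label{th:main}
Let $k\ge1$ and let $\alpha$ be a totally ergodic action of $\ZZ^k$ by automorphisms of a compact nilmanifold $M$.
\begin{enumerate}
\item A function $f\in C^\infty(M)$ sums to zero over every finite orbit if and only if $f=\sum_{i=1}^k(h_i\circ\alpha(a_i)-h_i)$ for some $h_i\in C^\infty(M)$.
\item For $1\le n\le k-1$, every smooth cocycle of degree $n$ is smoothly cohomologous to a constant cocycle.
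\end{enumerate}
\end{theorem}

\begin{proof}
Part (2) is the first assertion of Proposition~\ref{P:descent}. In (1) it is clear that coboundaries sum to zero over finite orbits. For the converse, by Proposition~\ref{P:descent} it suffices to show that a smooth null function $f$ on $[N]$ has $\int f=0$ and $\Pi f=0$. We use induction on $\dim N$, the case $\dim N=0$ being trivial.

The semisimple and unipotent parts of the $\alpha(a)$ are commuting automorphisms of $N$, and they depend multiplicatively on $a$. They and their inverses are integral over $\ZZ$, so they preserve a common lattice. This gives a Jordan datum with $S=A=\ZZ^k$. The semisimple parts have the same eigenvalues as the $\alpha(a)$ on $\fn/[\fn,\fn]$. Hence they act totally ergodically on each $U_m\backslash[N]$, and Theorem~\ref{th:mixing} applies to them.

Take Fourier coefficients along the centre $E$ of $N$. By Proposition~\ref{P:separation} with $\xi=0$, the function $f_0$ on $[N/E]$ is null. The induced action there is totally ergodic, so by induction $\int f=\int f_0=0$ and $\Pi f_0=0$. Now let $g$ be smooth. For $\xi\ne0$ the group $S_\xi$ mixes $V(N,\xi)$, so Propositions~\ref{P:separation} and \ref{P:induction} give
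\[
\ip{\Pi f}{g_\xi}=\Pi_{A_\xi}(f^\xi,g_\xi)=0 .
\]
Also $\ip{\Pi f}{g_0}=\ip{\Pi f_0}{g_0}=0$. Since $g=\sum_\xi g_\xi$ in the smooth topology, $\Pi f=0$.
\end{proof}

\begin{corollary}
Both conclusions of Theorem~\ref{th:main} hold for:
\begin{enumerate}
\item an affine action of $\ZZ^k$ on a compact infranilmanifold which has a finite orbit, provided that for $a\ne0$ the linear part of $\alpha(a)$ has no root of unity as an eigenvalue on $\fn/[\fn,\fn]$;
\item a smooth action of $\ZZ^k$, $k\ge2$, on a compact nilmanifold $M$ which contains an Anosov diffeomorphism, provided that for $a\ne0$ the map $\alpha(a)$ has no root of unity as an eigenvalue on $H_1(M,\QQ)$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the lifts of the action to the canonical nilmanifold cover form an extension of $A=\ZZ^k$ by the finite deck group. This extension has a free abelian subgroup $A'$ of finite index which commutes with the deck group and fixes a point. With that point as origin, $A'$ acts totally ergodically by automorphisms. We regard $A'$ also as a subgroup of $A$.

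Let $V$ be the space of smooth functions of mean zero on the infranilmanifold. Averaging over the deck group, we get $H_j(A',V)=0$ for $j\ge1$ from Proposition~\ref{P:descent}. This group surjects onto $H_j(A,V)$. If $f$ sums to zero over the finite orbits of $A$, then $\sum_{a\in A/A'}f\circ\alpha(a)$ does so for $A'$ on the cover. By Theorem~\ref{th:main} and averaging it is a coboundary, and it is cohomologous to $[A:A']f$.

In (2) the linearisation has no factor of rank one. By the theorem of Rodriguez Hertz and Wang \cite{RHW}, a smooth Anosov action on a nilmanifold with this property is smoothly conjugate to an affine action. The periodic points of the Anosov element of any given period form a finite invariant set, so there is a finite orbit and (1) applies.
\end{proof}

\appendix

\section{Splitting of wave front sets}

The following is the smooth counterpart of a decomposition theorem of Bengel and Schapira \cite{BS}.

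\begin{lemma}\label{L:supple}
Let $M$ be a closed manifold and let $\Sigma_1,\Sigma_2$ be closed subsets of its cosphere bundle. A distribution $\phi$ with $\WF(\phi)\subset\Sigma_1\cup\Sigma_2$ can be written as $\phi_1+\phi_2$ with $\WF(\phi_i)\subset\Sigma_i$.
\end{lemma}

\begin{proof}
Let $O$ be the complement of $\Sigma_1\cap\Sigma_2$. Choose a locally finite partition of unity $(\chi_j)$ on $O$ with compact supports, each of which misses $\Sigma_1$ or $\Sigma_2$. Let $J$ be the set of $j$ for which the support misses $\Sigma_2$. Let $P_j$ be the pseudodifferential operator of order zero attached to $\chi_j$ by a linear quantisation which takes $1$ to the identity, modulo smoothing operators. Then $\WF(P_j\phi)$ lies in $\Sigma_1$ for $j\in J$, and in $\Sigma_2$ for $j\notin J$. Choose also operators $B_1,B_2,\dots$ of order zero, with compact microsupports in $O$, whose elliptic sets cover $O$.

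Suppose that $\phi\in H^s(M)$. Mollifying $P_j\phi$, we find smooth functions $g_j$ such that $\norm{P_j\phi-g_j}_{H^s}\le2^{-j}$, and such that $\norm{B_i(P_j\phi-g_j)}_{C^j}\le2^{-j}$ whenever $i\le j$ and the microsupport of $B_i$ misses the support of $\chi_j$. Put
\[
\phi_1=\sum_{j\in J}(P_j\phi-g_j),\qquad\phi_2=\phi-\phi_1 .
\]
On the elliptic set of each $B_i$, the distribution $\phi_1$ agrees microlocally with a finite sum of $P_j\phi$ with $j\in J$, and $\phi_2$ agrees with a finite sum of $P_j\phi$ with $j\notin J$. This proves the inclusions on $O$, and outside $O$ there is nothing to prove.
\end{proof}

\section{The primes used in the proof of Theorem~\ref{th:heis}}

Let $\Omega$ be a Galois number field. The first lemma is Chevalley's theorem \cite{Che}. We give the proof because we need the primes to be split.

\begin{lemma}\label{L:chevalley}
Let $\Delta\subset\Omega^\times$ be finitely generated and let $n\ge1$. There are finitely many primes of $\Omega$, lying over distinct completely split rational primes outside any given finite set, such that every $x\in\Delta$ congruent to $1$ modulo all of them lies in $\Delta^n$.
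\end{lemma}

\begin{proof}
Let $w$ be the number of roots of unity in $\Omega$. We use only primes which do not divide $w$ and at which $\Delta$ consists of units. The group $\widetilde\Delta$ of elements of $\Omega^\times$ having a power in $\Delta$ is finitely generated, so $e=[\widetilde\Delta:\Delta]$ is finite. Choose a prime $\mathfrak P_0$ over a completely split prime $p_0$, and put $m=wen(p_0-1)$ and $\Omega'=\Omega(\mu_m)$.

For each class in $\Delta/\Delta^m$ which does not consist of $m$th powers in $\Omega'$, Chebotarev's theorem gives infinitely many primes of degree one of $\Omega'$ modulo which it is not an $m$th power. Choose one for each class, restrict these primes to $\Omega$, and add $\mathfrak P_0$.

If $x\equiv1$ at all these primes then $x=y^m$ for some $y\in\Omega'$. The Galois group of $\Omega'/\Omega$ is abelian. So if its element $\tau$ acts on $\mu_m$ by the power $j$, then $\tau(y)/y^j\in\Omega$, and $x^{1-j}$ is an $m$th power in $\Omega$. The greatest common divisor of $m$ and these numbers $j-1$ is $w$. Hence $x^w$ is an $m$th power in $\Omega$, and $x=\epsilon y_1^{m/w}$ with $y_1\in\widetilde\Delta$ and $\epsilon$ a root of unity. Reduction modulo $\mathfrak P_0$ shows that $\epsilon=1$. As $y_1^e\in\Delta$, we get $x\in\Delta^n$.
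\end{proof}

The second lemma is a weak form of the construction in \cite{APR}. It uses the following consequence of the Siegel--Walfisz theorem for number fields \cite{Mit,Gol}. For large $x$, and uniformly for $d\le(\log x)^7$, there are $\gg x/(d\log x)$ primes $p\le x$ which split completely in $\Omega$ and satisfy $p\equiv1\pmod d$.

\begin{lemma}\label{L:smooth}
For every large $z$ there are a positive integer $L\le e^{4z}$ and at least $z^4$ primes $p\le e^z$, completely split in $\Omega$, such that $p-1$ divides $L$.
\end{lemma}

\begin{proof}
Put $x=e^z$, and let $d$ run over the products of six distinct primes in $(z,2z]$. There are $\gg(z/\log z)^6$ such numbers, and $z^6<d\le64z^6\le(\log x)^7$. So there are $\gg x/(z(\log z)^6)$ pairs $(d,p)$ with $p\le x$ completely split and $d\mid p-1$. The quotient $(p-1)/d$ takes at most $x/z^6$ values. Hence one value $j$ occurs for $\gg z^5/(\log z)^6$ pairs, and these pairs have distinct primes $p$. Take $L$ to be $j$ times the product of the primes in $(z,2z]$. Then $L\le e^z4^{2z}\le e^{4z}$.
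\end{proof}

\begin{thebibliography}{99}

\bibitem{APR} L.~M.~Adleman, C.~Pomerance and R.~S.~Rumely, \emph{On distinguishing prime numbers from composite numbers}, Ann. of Math. \textbf{117} (1983), 173--206.

\bibitem{BS} G.~Bengel and P.~Schapira, \emph{D\'ecomposition microlocale analytique des distributions}, Ann. Inst. Fourier \textbf{29} (1979), 101--124.

\bibitem{Che} C.~Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan \textbf{3} (1951), 36--44.

\bibitem{FKS} D.~Fisher, B.~Kalinin and R.~Spatzier, \emph{Global rigidity of higher rank Anosov actions on tori and nilmanifolds}, J. Amer. Math. Soc. \textbf{26} (2013), 167--198.

\bibitem{Gol} L.~J.~Goldstein, \emph{A generalization of the Siegel--Walfisz theorem}, Trans. Amer. Math. Soc. \textbf{149} (1970), 417--429.

\bibitem{GS} A.~Gorodnik and R.~Spatzier, \emph{Mixing properties of commuting nilmanifold automorphisms}, Acta Math. \textbf{215} (2015), 127--159.

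\bibitem{KK1} A.~Katok and S.~Katok, \emph{Higher cohomology for abelian groups of toral automorphisms}, Ergodic Theory Dynam. Systems \textbf{15} (1995), 569--592.

\bibitem{KK2} A.~Katok and S.~Katok, \emph{Higher cohomology for abelian groups of toral automorphisms II. The partially hyperbolic case, and corrigendum}, Ergodic Theory Dynam. Systems \textbf{25} (2005), 1909--1917.

\bibitem{KS} A.~Katok and R.~Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES \textbf{79} (1994), 131--156.

\bibitem{Kir} A.~A.~Kirillov, \emph{Unitary representations of nilpotent Lie groups}, Uspekhi Mat. Nauk \textbf{17} (1962), no.~4, 57--110.

\bibitem{Liv} A.~N.~Liv\v{s}ic, \emph{Cohomology of dynamical systems}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{36} (1972), 1296--1320.

\bibitem{LMM} R.~de la Llave, J.~M.~Marco and R.~Moriy\'on, \emph{Canonical perturbation theory of Anosov systems and regularity results for the Liv\v{s}ic cohomology equation}, Ann. of Math. \textbf{123} (1986), 537--611.

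\bibitem{Mit} T.~Mitsui, \emph{Generalized prime number theorem}, Japan. J. Math. \textbf{26} (1956), 1--42.

\bibitem{Par} W.~Parry, \emph{Ergodic properties of affine transformations and flows on nilmanifolds}, Amer. J. Math. \textbf{91} (1969), 757--771.

\bibitem{PP} A.~Polishchuk and L.~Positselski, \emph{Quadratic algebras}, University Lecture Series 37, Amer. Math. Soc., 2005.

\bibitem{Ram} F.~A.~Ram\'{\i}rez, \emph{Invariant distributions and cohomology for geodesic flows and higher cohomology of higher-rank Anosov actions}, J. Funct. Anal. \textbf{265} (2013), 1002--1063.

\bibitem{RHW} F.~Rodriguez Hertz and Z.~Wang, \emph{Global rigidity of higher rank abelian Anosov algebraic actions}, Invent. Math. \textbf{198} (2014), 165--209.

\bibitem{Roh} D.~E.~Rohrlich, \emph{Nonvanishing of $L$-functions for $GL(2)$}, Invent. Math. \textbf{97} (1989), 381--403.

\bibitem{Seg} D.~Segal, \emph{Polycyclic groups}, Cambridge Tracts in Mathematics 82, Cambridge University Press, 1983.

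\bibitem{Vee} W.~A.~Veech, \emph{Periodic points and invariant pseudomeasures for toral endomorphisms}, Ergodic Theory Dynam. Systems \textbf{6} (1986), 449--473.

\bibitem{Wei} A.~Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964), 143--211.

\bibitem{Wil} A.~Wilkinson, \emph{The cohomological equation for partially hyperbolic diffeomorphisms}, Ast\'erisque \textbf{358} (2013), 75--165.

\end{thebibliography}

\end{document}
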